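\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theox}{Theorem}
\renewcommand{\thetheox}{\Alph{theox}}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hof}{\mathrm{Hof}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{[pt]}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\eps}{\varepsilon}
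\newcommand{\gm}{\gamma_{\max}}

\title{Iterates of Hamiltonian diffeomorphisms and\\ the spectral norm over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the iterates of a non-trivial Hamiltonian diffeomorphism of a torus of any dimension stay away from the identity in Hofer's metric, in the $C^0$-metric, and in the spectral metric over $\Z$. The same holds on all symplectically hyperbolic manifolds, and on a larger class of symplectically aspherical ones. For these manifolds this answers a question of Polterovich from 2002, which had been settled in dimension two. The result is quantitative: up to a factor depending only on the dimension, late iterates are at least as large over $\Z$ as any fixed iterate is over $\Q$. The proof studies the $k$-th iterate in a characteristic comparable to $k$.
\end{abstract}

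\tableofcontents

\section{Introduction}

\subsection{Context}

Floer homology over a ring $R$ gives a conjugation-invariant norm $\gamma_R$ on the group $\Ham(M,\omega)$, the spectral norm. Kawamoto and Shelukhin \cite{KS} showed that the choice of $R$ matters. The norm $\gamma_\Z$ dominates the norms over all fields, and on $\C P^n$ with $n>1$ it is unbounded although each of those is bounded. They also asked how $\gamma_\Z$ behaves along the iterates of a pseudo-rotation.

Here we use the dependence on coefficients to study a basic problem about iterates. Recall that $(M,\omega)$ is \emph{symplectically aspherical} if $[\omega]$ and $c_1$ vanish on $\pi_2(M)$.

\begin{question}[Polterovich, 2002; see \cite{AS26}]\label{question}
Let $(M,\omega)$ be closed and symplectically aspherical, and let $\phi\in\Ham(M,\omega)$ be different from the identity. Are the iterates $\phi^k$, $k\ge1$, bounded away from the identity in Hofer's metric?
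\end{question}

The question is equally natural for the spectral metric, where it is known as the $\gamma$-rigidity conjecture, and for the $C^0$-metric; see \cite{GG19,AS26}. Some assumption on $M$ is needed, since rotations of $\C P^n$ are recurrent in all three metrics.

In the aspherical case Polterovich \cite{Pol02} excluded elements of finite order, and Shelukhin \cite{Sh24} excluded continuous actions of the $p$-adic integers. \c{C}ineli, Ginzburg and G\"urel \cite{CGG24} proved non-recurrence for $C^\infty$-generic $\phi$. The closest earlier work is that of Alizadeh and Shelukhin \cite{AS26}. They answer Question \ref{question} for surfaces, using invariant annuli from two-dimensional dynamics. In higher dimensions they treat autonomous flows on symplectically hyperbolic manifolds.

\subsection{Non-recurrence}\label{sec:main}

Call a class in $H^2(M;\R)$ \emph{bounded} if a form representing it has a bounded primitive on the universal cover. This does not depend on the form.

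\begin{definition}
A closed symplectically aspherical manifold \emph{satisfies condition} (B) if $a[\omega]+b\,c_1$ is bounded for some $a,b\ge0$, not both zero.
\end{definition}

Condition (B) holds in each of the following cases.
\begin{itemize}
\item $c_1=0$. This includes all symplectic tori $T^{2n}$ with a linear form, and nilmanifolds with an invariant form.
\item $[\omega]$ is bounded, that is, $M$ is symplectically hyperbolic. This includes negatively curved manifolds and compact quotients of Hermitian symmetric spaces of non-compact type.
\item $M$ is the product of a torus with a negatively curved manifold or with such a quotient. Here $c_1$ is bounded.
\item $c_1$ is a negative multiple of $[\omega]$.
\end{itemize}

Our main result makes no assumption on the dimension or on the diffeomorphism.

\begin{theox}\label{thm:A}
Let $(M,\omega)$ satisfy \textup{(B)}, and let $\phi\in\Ham(M,\omega)$, $\phi\neq\id$. Then
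\[
\inf_{k\ge1}\|\phi^k\|_{\Hof}>0,\qquad \inf_{k\ge1}\gamma_\Z(\phi^k)>0,\qquad \inf_{k\ge1}d_{C^0}(\phi^k,\id)>0 .
\]
\end{theox}

\begin{corol}\label{cor:R2n}
Every compactly supported symplectomorphism $\phi\ne\id$ of $\R^{2n}$ satisfies $\inf_{k\ge1}d_{C^0}(\phi^k,\id)>0$.
\end{corol}

Theorem \ref{thm:A} follows from an estimate whose constant depends only on the dimension. Set
\[
\gm:=\sup_{p\text{ prime}}\gamma_{\F_p},\qquad\text{so that}\qquad \gm\le\gamma_\Z\le\|\cdot\|_{\Hof}.
\]

\begin{theox}\label{thm:B}
Let $(M^{2n},\omega)$ satisfy \textup{(B)}. For every $\phi\in\Ham(M,\omega)$,
\[
\liminf_{k\to\infty}\gm(\phi^k)\ \ge\ \frac1{4n}\,\sup_{l\ge1}\gamma_\Q(\phi^l).
\]
\end{theox}

In particular, if the sequence $\gamma_\Q(\phi^k)$ is unbounded, then $\gamma_\Z(\phi^k)$ and $\|\phi^k\|_{\Hof}$ tend to infinity.

\subsection{Prime iterates and flows}\label{sec:prime}

The following two statements do not need condition (B).

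\begin{theox}\label{thm:C}
Let $(M^{2n},\omega)$ be closed and symplectically aspherical. For every odd prime $p$ and every $\phi\in\Ham(M,\omega)$,
\[
\gamma_{\F_p}(\phi^p)\ \ge\ \frac1{4n}\,\gamma_{\F_p}(\phi).
\]
\end{theox}

\begin{corol}\label{cor:flow}
Every autonomous Hamiltonian flow $\phi^t$ on a closed symplectically aspherical manifold of dimension $2n$ satisfies
\[
\liminf_{t\to\infty}\gm(\phi^t)\ \ge\ \frac1{4n}\,\sup_{s>0}\gamma_\Q(\phi^s).
\]
\end{corol}

Thus Question \ref{question} has a positive answer for autonomous maps on all closed symplectically aspherical manifolds.

\subsection{Method}

The starting point is the equivariant pants product of Seidel \cite{Sei15} and Shelukhin--Zhao \cite{SZ21}. Applied to the point class, it gives a $\Z/p$-equivariant Floer cycle of $\phi^p$ whose action is negative and proportional to $p$. This way of using Steenrod operations is due to Shelukhin \cite{Sh20}. Comparing $\phi^p$ with $\phi$ through the lengths of bars is the method of \cite{Sh22}, and we use the bound of Kislev--Shelukhin \cite{KiS21} on these lengths. There are three further steps.

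First, if $\phi^p$ is small, the equivariant cycle can be simplified one degree at a time, each time at a small cost in action. Only $2n(p-1)$ degrees occur, so the total cost is small compared with $p$. This gives Theorem \ref{thm:C}.

Second, a return time $k$ need not be prime. We choose a prime $p=k+r$ with $r=o(k)$, so that $\phi^p$ is close to $\phi^r$. By (B), the Floer complex of $\phi^r$ has no generators whose action and degree are both negative of order $p$. So the simplification still works in all but the last few degrees.

Third, we handle these last degrees by a separate estimate, Proposition \ref{prop:low}. It uses a family of polynomials to cut a loop of length $p$ into blocks of a fixed length, although no such cutting is $\Z/p$-symmetric. This step is what allows us to treat tori.

\section{Preliminaries}

\subsection{Conventions and notation}

Throughout, $(M^{2n},\omega)$ is closed, connected and symplectically aspherical.
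\begin{itemize}
\item Hamiltonians $H_t$ are $1$-periodic in $t$ and have mean zero on $M$. The time-one map is $\phi_H$. We write $F\#G$ and $\overline H$ for the Hamiltonians of the product and inverse isotopies.
\item $H^{(k)}$ is $H$ regarded as a Hamiltonian with time in $\R/k\Z$. It generates $\phi_H^k$.
\item The Floer complex $CF_*(H)$ of a non-degenerate $H$ is generated by the contractible periodic orbits. It is graded so that $HF_*(H)\cong H_*(M)$.
\item The action of an orbit $x$ with capping disc $\Delta$ is $\A(x)=\int H_t(x(t))\,dt-\int_\Delta\omega$. The action of a chain is the largest action of a generator occurring in it. The differential $d$ lowers both action and degree.
\end{itemize}

\subsection{Spectral invariant theory}

For a field $\K$ and a non-zero class $\alpha\in H_*(M;\K)$, the spectral invariant $c_\K(H,\alpha)$ is the least action of a Floer cycle representing $\alpha$. It extends to degenerate $H$ by continuity. The spectral norm is $\gamma_\K(\phi_H)=c_\K(H,[M])+c_\K(\overline H,[M])$. We need the following facts.

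\medskip\noindent\textbf{(S1)} \cite{Sch00} The invariants $c_\K$ are $1$-Lipschitz in the Hamiltonian for the norm $\int\max|H_t|\,dt$. The number $\gamma_\K(\phi_H)$ depends only on $\phi_H$, and $\gamma_\K$ is a non-degenerate norm. Moreover $c_\K(H,\pt)=-c_\K(\overline H,[M])\le0$, so that
\begin{equation}\label{eq:gamma}
\gamma_\K(\phi_H)=-c_\K(H,\pt)-c_\K(\overline H,\pt).
\end{equation}
The inequalities $\gamma_{\F_p}\le\gamma_\Z\le\|\cdot\|_{\Hof}$ follow from the change of coefficients in \cite{KS} and from Hofer continuity.

\medskip\noindent\textbf{(S2)} For fixed $H$ we have $c_{\F_p}(H,\pt)\to c_\Q(H,\pt)$ as $p\to\infty$. Indeed, for non-degenerate $H$ the filtered complex is finite and defined over $\Z$, so equality holds for large $p$. The general case follows from the Lipschitz bound, which is independent of $p$.

\medskip\noindent\textbf{(S3)} \emph{Let $G$ and $F\#G$ be non-degenerate and let $\kappa>\gamma_\K(\phi_F)$. Suppose that $G$ has no orbit of degree $i$ and action less than $\alpha+\kappa$. Then every cycle in $CF_i(F\#G;\K)$ of action less than $\alpha$ bounds a chain of action less than $\alpha+\kappa$.}

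This is a consequence of the interleaving of \cite{KiS21}. Multiply by a cycle for $\overline F$, and then by a cycle for $F$, both representing $[M]$ with nearly minimal action. This factors the natural map $HF_i^{<\alpha}(F\#G)\to HF_i^{<\alpha+\kappa}(F\#G)$ through a group $HF_i^{<\alpha'}(G)$. Since $c_\K(F,[M])\ge0$, we have $\alpha'\le\alpha+\kappa$, and that group is zero.

\medskip\noindent\textbf{(S4)} \emph{If $\phi_i\to\id$ in the $C^0$-metric, then $\gm(\phi_i)\to0$.}

For a single field this is the theorem of Buhovsky--Humili\`ere--Seyfaddini \cite{BHS21}. Their proof is uniform in the field. It writes $\phi\times\phi^{-1}$ as the product of a map supported in a small ball and a $C^0$-small map that is the identity on a smaller ball. The first factor is estimated by a displacement energy and the second by spectrality, and $\gamma_\K(\phi\times\phi^{-1})=2\gamma_\K(\phi)$. None of the constants involves $\K$.

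\subsection{Equivariant Floer theory}\label{sec:eq}

We recall the construction of \cite{Sei15,SZ21}, in homological conventions. Let $p$ be an odd prime, take coefficients in $\F_p$, and assume that all iterates of $H$ are non-degenerate.

The group of $p$-th roots of unity $\zeta$ acts on $S^\infty\subset\C^\infty$ and rotates the loops $\R/p\Z\to M$. One uses an invariant Morse function on $S^\infty$ with one orbit of critical points in each index. Its gradient flow preserves the spheres $S^{2L+1}$ and commutes with the shift of coordinates. The Morse cochain complex of the quotient is
\[
\mathcal R=\F_p[[u]]\otimes\Lambda(\theta),\qquad e_{2i}=u^i,\quad e_{2i+1}=u^i\theta,
\]
with zero differential. The equivariant Floer complex is
\[
C_\eq=CF(H^{(p)})\otimes\mathcal R,\qquad \deg(xe_i)=\deg x-i,\qquad \A(xe_i)=\A(x).
\]
Its differential counts gradient lines in $S^\infty$ coupled to Floer cylinders. The quotient $C_\eq/u^{L+1}$ involves only the sphere $S^{2L+1}$.

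\medskip\noindent\textbf{(E1)} \emph{The differential $d_\eq$ is $u$-linear and does not increase the action. It has the form $d_\eq(xe_i)=\pm(dx)e_i+(\text{terms involving }e_j,\ j>i)$.}

\medskip\noindent\textbf{Caps.} Write the coordinate on $\C^*$ as $e^{-2\pi(s+it)}$. Fix a non-increasing function $\beta(s)$ equal to $1$ for $s\le0$ and to $0$ for $s\ge1$. For a monic polynomial $f$ of degree $N$, consider Floer's equation on $\C$ with the Hamiltonian term
\begin{equation}\label{eq:cap}
f^*\big(\beta(s)H_t\,dt\big).
\end{equation}
Near infinity, the branch of $f^{1/N}$ asymptotic to $z$ defines an input end for $H^{(N)}$. Counting rigid solutions for $f=z^N$ gives the \emph{augmentation} $\eps_N\colon CF_0(H^{(N)})\to\F_p$. It is a cocycle and takes the value $1$ on $\pt$.

Now let $f_w$, $w\in S^\infty$, be monic polynomials of degree $p$ with
\begin{equation}\label{eq:equiv}
f_{\zeta w}(\zeta z)=f_w(z).
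\end{equation}
Count rigid pairs $(\nu,v)$, where $\nu\colon\R\to S^\infty$ is a parametrized gradient line and $v$ solves Floer's equation for $f_{\nu(0)}$. On the input end the almost complex structure follows $\nu$, as it does in the definition of $d_\eq$. The count is a chain map $C_\eq\to\mathcal R$ of degree zero, and homotopic families give chain homotopic maps. Taking $f_w=z^p$ and shift-invariant data gives the following.

\medskip\noindent\textbf{(E2)} \emph{There is a $u$-linear chain map $\eps\colon C_\eq\to\mathcal R$ of degree zero such that $\eps(xe_i)=\eps_p(x)e_i$ if $\deg x=0$, and $\eps(xe_i)=0$ if $\deg x>0$.}

\medskip
This is the point-class component of the inverse equivariant PSS map.

\medskip\noindent\textbf{(E3)} \emph{Let $z\in CF_0(H)$ be a cycle representing $\pt$. There is a cycle $P(z)\in C_\eq$ of degree $-2n(p-1)$ such that $\A(P(z))\le p\,\A(z)$ and $\eps(P(z))$ is a non-zero multiple of $u^{n(p-1)}$.}

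\medskip
Here $P(z)$ is the image of $z^{\otimes p}$ under the equivariant pants product, which respects the action filtration \cite{SZ21}. The value of $\eps$ expresses the fact that the PSS maps identify this product with the quantum Steenrod power; see \cite{Wil23,Sh20} for $p=2$ and \cite{AS23,SW22} for odd $p$. Explicitly, glue caps to all the ends and deform the Hamiltonian term to zero. One obtains the equivariant count of holomorphic spheres sending the $p$-th roots of unity to a given point of $M$. These spheres are constant, so the count is the Euler class of $(\C^n)^p/\C^n$ with the cyclic action. That class is $((p-1)!)^n u^{n(p-1)}\ne0$.

All moduli spaces below are of the same kind as those above. There is no bubbling, since $\omega$ vanishes on $\pi_2(M)$. We use the standard transversality, compactness and gluing results for parametrized Floer equations, and only in dimensions zero and one.

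\section{Proofs}

\subsection{Proofs for Section \ref{sec:prime}}

We keep the setting of Section \ref{sec:eq} and put $D=2n(p-1)$.

\begin{lemma}\label{lem:push}
Let $0\le L\le D/2$ be an integer, and let $\kappa>0$ and $\alpha_0>p\,c_{\F_p}(H,\pt)$. Assume the following for all $i<-2L$ and all $\alpha\le\alpha_0+D\kappa$: every cycle in $CF_i(H^{(p)})$ of action less than $\alpha$ bounds a chain of action less than $\alpha+\kappa$.

Then there is a cycle $Z\in C_\eq$ of degree $-2L$ such that $\A(Z)<\alpha_0+D\kappa$ and $\eps(Z)$ is a non-zero multiple of $u^L$.
\end{lemma}

\begin{proof}
Let $z$ represent $\pt$ with minimal action. For $0\le j\le D-2L$ we construct cycles $Z_j$ homologous to $P(z)$, of the form
\[
Z_j=z_je_j+(\text{terms involving }e_{j'},\ j'>j),\qquad \A(Z_j)<\alpha_0+j\kappa .
\]
By (E3) we can take $Z_0=P(z)$.

Suppose that $Z_j$ is given and $j<D-2L$. By (E1), $z_j$ is a Floer cycle, and its degree is $j-D<-2L$. So $z_j=dy$ with $\A(y)<\alpha_0+(j+1)\kappa$. For the appropriate sign, $Z_{j+1}=Z_j\mp d_\eq(ye_j)$ has the required form.

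The last cycle can be written as $Z_{D-2L}=u^{D/2-L}Z$. Multiplication by $u$ is injective and commutes with $d_\eq$ and $\eps$. Hence $Z$ is a cycle and $u^{D/2-L}\eps(Z)=\eps(P(z))$. The claim follows from (E3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We omit the field $\F_p$ from the notation. By continuity we may assume that $\phi=\phi_H$ and that all iterates of $H$ are non-degenerate. Let $\kappa>\gamma(\phi^p)$.

A $C^2$-small Morse function $G$ has no orbits of negative degree. Apply (S3) to such a $G$, with $F\#G$ a reparametrization of $H^{(p)}$. If $G$ is small enough, then $\gamma(\phi_F)<\kappa$. So the assumption of Lemma \ref{lem:push} holds with $L=0$ and any $\alpha_0>p\,c(H,\pt)$.

Let $z_0$ be the coefficient of $e_0$ in the resulting cycle $Z$. It is a Floer cycle of degree zero, and $\eps_p(z_0)\ne0$ by (E2). So it represents a non-zero multiple of $\pt$. Letting $\kappa$ and $\alpha_0$ decrease to their lower limits, we obtain
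\[
c(H^{(p)},\pt)\le p\,c(H,\pt)+D\,\gamma(\phi^p).
\]
Add to this the same inequality for $\phi^{-1}$ and use \eqref{eq:gamma}. The result is
\[
p\,\gamma(\phi)\le(1+2D)\,\gamma(\phi^p)\le4np\,\gamma(\phi^p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Fix $s>0$. For large $t$, let $p$ be the least prime greater than $t/s$. By the prime number theorem, $t/p\to s$ as $t\to\infty$. Theorem \ref{thm:C} gives
\[
4n\,\gm(\phi^t)\ge\gamma_{\F_p}(\phi^{t/p}).
\]
The right-hand side tends to $\gamma_\Q(\phi^s)$, by (S1) and (S2).
\end{proof}

\subsection{An estimate in low equivariant degree}

The next proposition bounds the action of the cycles produced by Lemma \ref{lem:push} from below. For $L=0$ it is a form of the triangle inequality. The point is that the error term is linear in $L$ and does not depend on $p$.

\begin{prop}\label{prop:low}
For every $m\ge1$ there is a constant $C_m$, depending only on $(M,\omega)$, on $m$, and on a bound for the $C^1$-norm of $H$, with the following property. Let $p>m$ be an odd prime and let $0\le L<\lfloor p/m\rfloor$. Then every cycle $Z\in C_\eq$ with $\eps(Z)\not\equiv0 \bmod u^{L+1}$ satisfies
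\[
\A(Z)\ \ge\ -\frac pm\,\gamma_{\F_p}(\phi_H^m)-C_m(L+1).
\]
\end{prop}

\begin{proof}
Put $j=\lfloor p/m\rfloor$ and $S=S^{2L+1}\subset\C^{L+1}$. We construct a chain map $\eps'\colon C_\eq/u^{L+1}\to\mathcal R/u^{L+1}$ that is chain homotopic to $\eps$ and vanishes on all generators whose action is below the stated bound. Since $\mathcal R$ has zero differential, $\eps'$ and $\eps$ agree on cycles, and the proposition follows.

\medskip\noindent\emph{Step 1: an optimal cocycle for $H^{(m)}$.}
Let $c=c_{\F_p}(H^{(m)},\pt)$. By (S1), $-\gamma_{\F_p}(\phi_H^m)\le c\le0$. The augmentation $\eps_m$ vanishes on all cycles of action less than $c$. Its restriction to the subcomplex of action less than $c$ is therefore a coboundary. So there is a cochain $h\colon CF_{-1}(H^{(m)})\to\F_p$ such that the cocycle
\begin{equation}\label{eq:lambda}
\lambda=\eps_m+h\circ d
\end{equation}
vanishes on all generators of action less than $c$.

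Let $A_m$ bound the absolute values of the actions of all orbits of $H^{(m)}$. It can be chosen in terms of $m$ and the $C^1$-norm of $H$, since contractible loops of bounded length enclose bounded symplectic area.

\medskip\noindent\emph{Step 2: a family of polynomials.}
For $w=(w_0,\dots,w_L)\in S$ define
\[
g_w(z)=z^j+\sum_{i=0}^Lw_i^{\,j-i}z^i,\qquad f_w(z)=z^{p-mj}\,g_w(z)^m .
\]
Since $L<j$, these polynomials are monic of degrees $j$ and $p$. We have $g_{\zeta w}(\zeta z)=\zeta^jg_w(z)$, so $f_w$ satisfies \eqref{eq:equiv}.

Call a root of $g_w$ \emph{regular} if it is simple and non-zero. We claim that $g_w$ has at least $j-2L$ regular roots. Indeed,
\[
zg_w'-jg_w=\sum_{i=0}^L(i-j)\,w_i^{\,j-i}z^i
\]
is a non-zero polynomial of degree at most $L$. It vanishes to order at least $\mu-1$ at a root of $g_w$ of multiplicity $\mu$, and to order at least $\mu$ if that root is $0$. So the non-regular roots have total multiplicity at most $2L$.

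Let $\widetilde S$ be the set of pairs $(w,z)$ with $z$ a regular root of $g_w$. The projection $\widetilde S\to S$ is an equivariant local diffeomorphism. The function
\[
\rho(w,z)=|z\,g_w'(z)|
\]
on $\widetilde S$ is smooth, positive and invariant, and its superlevel sets $\{\rho\ge\rho_0\}$, $\rho_0>0$, are compact. Since $S$ is compact, there is $\delta>0$ such that every $g_w$ has at least $j-2L$ regular roots with $\rho>2\delta$.

Perturb $\rho$ slightly and invariantly near $\{\rho=\delta\}$, which is possible because the action on $S$ is free. We arrange that this level set is a hypersurface whose image in $S$ is self-transverse, and is in general position with respect to the spaces of gradient lines. Call a regular root \emph{open} if $\rho>\delta$, and \emph{critical} if $\rho=\delta$. Then:
\begin{itemize}
\item every $g_w$ has at least $j-2L$ open roots, and hence at most $2L$ critical roots;
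\item the points $w$ with exactly $q$ critical roots form a stratum of codimension $q$ in $S$, which is co-oriented by an ordering of these roots.
\end{itemize}

\medskip\noindent\emph{Step 3: a family of Floer equations.}
At a regular root, $f_w$ vanishes to order exactly $m$. By compactness we can choose $s_0$ so large that the following holds whenever $\rho(w,z)\ge\delta/2$. The component $U(w,z)$ of $\{|f_w|<e^{-2\pi(s_0-1)}\}$ containing $z$ is a disc, on which each branch of $f_w^{1/m}$ is a coordinate. A choice of branch identifies $U(w,z)\setminus\{z\}$ with the half-cylinder $(s_0-1,\infty)\times\R/m\Z$.

Fix a smooth function $\sigma\colon[\delta/2,\delta)\to[0,\infty)$ that vanishes near $\delta/2$ and tends to infinity at $\delta$. Start from the Hamiltonian term $f_w^*(\beta(s-s_0)H_t\,dt)$ on $\C$, and modify it inside the discs $U(w,z)$ as follows.
\begin{itemize}
\item If $\delta/2\le\rho(w,z)<\delta$, replace $s_0$ by $s_0+\sigma(\rho(w,z))$. This inserts a neck, whose length tends to infinity as $\rho\to\delta$.
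\item If $z$ is open or critical, remove the point $z$ and omit the cut-off $\beta$. The disc becomes an output end for $H^{(m)}$.
\end{itemize}
On the output ends and on the long necks we use the almost complex structure defining $CF(H^{(m)})$. As $\rho\to\delta$ from below, we require the data beyond the neck to converge to those defining $\eps_m$.

These requirements depend on the branch of $f_w^{1/m}$ at $z$. We therefore use all $m$ branches at each root with $\rho>\delta/2$, each with weight $1/m\in\F_p$. For $\rho$ close to $\delta/2$ we take the data to be independent of the branch, so that the weights match across $\rho=\delta/2$. Locally on $S$ this gives finitely many families of equations, and the whole collection is equivariant. We make them all regular by an equivariant perturbation near the input end, which changes the energy by at most $1$.

\medskip\noindent\emph{Step 4: the map $\eps'$.}
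As in Section \ref{sec:eq}, we count rigid pairs $(\nu,v)$. Now $\nu$ is a gradient line in $S$ with $w=\nu(0)$ in any one of the strata, and $v$ solves the equation of Step 3 for $w$. Let $y_z$ denote the limit of $v$ at the output end $z$. Besides its sign and the weights of Step 3, the pair is counted with the factor
\[
\prod_{z\text{ open}}\lambda(y_z)\prod_{z\text{ critical}}h(y_z).
\]
The cochain $h$ is odd. Reordering the critical roots therefore changes both the Koszul sign and the co-orientation of the stratum by the sign of the permutation, so the count is well defined. A critical root imposes one condition on $w$, and its output has degree $-1$. So the resulting map $\eps'$ has degree zero.

To see that $\eps'$ is a chain map, consider the ends of the one-dimensional moduli spaces. Breaking at the input end and breaking of $\nu$ give the usual terms, which add up to $\pm\eps'\circ d_\eq$. Breaking at an open root contributes a factor $\lambda\circ d=0$. The remaining ends all involve a root $z$ that is critical in the limit. They are of three kinds:
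\begin{enumerate}
\item $\rho(w,z)$ decreases to $\delta$. The output at $z$ is evaluated by $\lambda$.
\item $\rho(w,z)$ increases to $\delta$. The neck breaks and a cap splits off, so the output at $z$ is evaluated by $\eps_m$.
\item The root $z$ is already critical, and a Floer cylinder breaks off at $z$. The output at $z$ is evaluated by $h\circ d$.
\end{enumerate}
In all three cases the same rigid configurations occur, apart from the evaluation at $z$. The first two kinds come from opposite sides of the hypersurface $\{\rho=\delta\}$ and so have opposite signs. We choose the co-orientation of this hypersurface so that the total factor at $z$ is $\pm(\lambda-\eps_m-h\circ d)$. This vanishes by \eqref{eq:lambda}.

Now carry out the same construction over $S\times[0,1]$, with $\rho$ replaced by a generic perturbation of $\tau\rho$, $\tau\in[0,1]$. This gives a chain homotopy from $\eps'$ to the map defined by the unmodified term $f_w^*(\beta(s-s_0)H_t\,dt)$. Next deform $s_0$ to $0$, and deform $f_w$ linearly to $z^p$. Both deformations preserve \eqref{eq:equiv}. Hence $\eps'$ is chain homotopic to $\eps$ modulo $u^{L+1}$.

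\medskip\noindent\emph{Step 5: the action estimate.}
The Hamiltonian term $H_t\,dt$ is flat. So the curvature of the term in Step 3 is supported where the cut-off varies. There it is the pull-back, by the holomorphic map $f_w$, of a translate of $\beta'(s)H_t\,ds\wedge dt$. Each sheet of $f_w$ on which the cut-off takes place thus contributes at most $\max|H|$ to the energy identity. Each open root removes $m$ of these sheets, so at most
\[
p-m(j-2L)\le m(2L+1)
\]
of them remain. A solution with input $x$ therefore satisfies
\[
\A(x)\ \ge\ \sum_z\A(y_z)-m(2L+1)\max|H|-1 .
\]
If it contributes to $\eps'$, then $\A(y_z)\ge c$ at each open root, and $\A(y_z)\ge-A_m$ at each critical root. There are at most $j$ open roots and at most $2L$ critical roots, and $c\le0$. Hence
\[
\A(x)\ \ge\ jc-2LA_m-m(2L+1)\max|H|-1 .
\]
This is the required bound, with $C_m=2A_m+2m\max|H|+1$.
\end{proof}

\subsection{Proofs for Section \ref{sec:main}}

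Condition (B) enters only through the following lemma.

\begin{lemma}\label{lem:location}
Suppose that $a[\omega]+b\,c_1$ is bounded. There is a constant $C$, depending only on $(M,\omega)$, $a$, $b$ and a bound for the $C^2$-norm of $H$, such that for all $r\ge1$ every non-degenerate contractible orbit $x$ of $H^{(r)}$ satisfies
\[
\Big|\,a\,\A(x)+\frac b2\deg x\,\Big|\le Cr .
\]
\end{lemma}

\begin{proof}
Fix a unitary connection on $TM$, with first Chern form $\varrho$, and let $\Delta$ be a capping disc of $x$. Clearly $\A(x)=-\int_\Delta\omega+O(r)$.

In a parallel frame along $x$, the linearized flow is a path of symplectic matrices of duration $r$ and with bounded logarithmic derivative. Its rotation number is therefore $O(r)$. On the determinant line, the parallel frame and the frame that extends over $\Delta$ differ by a rotation through $\int_\Delta\varrho$ turns. Hence $\deg x=-2\int_\Delta\varrho+O(r)$. It follows that
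\[
a\,\A(x)+\frac b2\deg x=-\int_\Delta(a\omega+b\varrho)+O(r).
\]
Lift $\Delta$ to the universal cover, where $a\omega+b\varrho$ has a bounded primitive. By Stokes' theorem, the integral is at most a constant times the length of $x$, which is $O(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\phi=\phi_H$ and $\kappa_0=\liminf_{k\to\infty}\gm(\phi^k)$. We may assume that $\kappa_0$ is finite. Fix an infinite set $\mathcal N$ of positive integers along which $\gm(\phi^k)\to\kappa_0$. Fix $l\ge1$, and let $G$ be $H^{(l)}$ reparametrized to have period one. We claim that
\begin{equation}\label{eq:claim}
c_\Q(G,\pt)\ge-2n\kappa_0 .
\end{equation}
The number $\kappa_0$ is the same for $\phi^{-1}$. So \eqref{eq:claim} for $\phi$ and for $\phi^{-1}$, together with \eqref{eq:gamma}, gives $\gamma_\Q(\phi^l)\le4n\kappa_0$. This is the assertion of the theorem.

Suppose that \eqref{eq:claim} fails. Choose $\kappa>\kappa_0$ and $\eta>0$ such that
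\[
c_\Q(G,\pt)<-2n\kappa-3\eta .
\]

\emph{Choice of the block length.} By the triangle inequality, $\gm(\phi_G^m)\le l\,\gm(\phi^m)$, which is bounded for $m\in\mathcal N$. So we can fix $m$ with $\gm(\phi_G^m)<\eta m$. Let $C_m$ be the constant of Proposition \ref{prop:low} for $G$, and let $C$ be the constant of Lemma \ref{lem:location} for $H$. We take both to be valid for all Hamiltonians in a fixed $C^2$-neighbourhood of $H$. Fix $\xi\in(0,\frac1{2m})$ with $C_m\xi<\eta$.

\emph{Choice of the prime.} For $k\in\mathcal N$, let $p$ be the least prime greater than $k/l$, and set
\[
r=lp-k\ge1,\qquad L=\lfloor\xi p\rfloor .
\]
By the prime number theorem, $r/p\to0$ as $k\to\infty$. Using this and (S2), we can fix $k\in\mathcal N$ so large that $p>\max(m,2)$, $L<\lfloor p/m\rfloor$, $L\le n(p-1)$, and
\begin{gather}
\gamma_{\F_p}(\phi^k)<\kappa,\qquad c_{\F_p}(G,\pt)<-2n\kappa-3\eta,\qquad \gamma_{\F_p}(\phi_G^m)<\eta m,\label{eq:open}\\
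a(3\eta p-\kappa)+bL>Cr,\qquad \eta p>C_m.\label{eq:large}
\end{gather}
The first inequality in \eqref{eq:large} can be achieved because $a$ or $b$ is positive.

The inequalities \eqref{eq:open} are strict, and $k$ and $p$ are now fixed. So after a $C^\infty$-small perturbation of $H$, and the corresponding perturbation of $G$, we may assume in addition that all iterates of $H$ are non-degenerate.

\emph{The contradiction.} Let $i<-2L$ and $\alpha\le-3\eta p$. An orbit $x$ of $H^{(r)}$ of degree $i$ and action less than $\alpha+\kappa$ would satisfy
\[
a\,\A(x)+\frac b2\deg x\le-a(3\eta p-\kappa)-bL<-Cr .
\]
By Lemma \ref{lem:location} there is no such orbit. Now $G^{(p)}$ is a reparametrization of $H^{(k+r)}$, and $\gamma_{\F_p}(\phi^k)<\kappa$. By (S3), every cycle in $CF_i(G^{(p)})$ of action less than $\alpha$ bounds a chain of action less than $\alpha+\kappa$.

Put $\alpha_0=-(2n\kappa+3\eta)p$. Then $\alpha_0>p\,c_{\F_p}(G,\pt)$ by \eqref{eq:open}, and $\alpha_0+2n(p-1)\kappa\le-3\eta p$. So Lemma \ref{lem:push} applies to $G$. It gives an equivariant cycle $Z$ such that $\eps(Z)$ is a non-zero multiple of $u^L$ and
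\[
\A(Z)<-3\eta p .
\]
On the other hand, Proposition \ref{prop:low} gives
\[
\A(Z)\ \ge\ -\eta p-C_m(\xi p+1)\ \ge\ -2\eta p-C_m\ >\ -3\eta p .
\]
This contradiction proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Since $\gamma_\Q(\phi)>0$, Theorem \ref{thm:B} gives $\liminf_k\gm(\phi^k)>0$. In particular $\phi$ has infinite order, so each $\gm(\phi^k)$ with $k\ge1$ is positive. Hence $\inf_{k\ge1}\gm(\phi^k)>0$. The first two assertions follow from $\gm\le\gamma_\Z\le\|\cdot\|_{\Hof}$, and the third follows from (S4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:R2n}]
Embed a ball containing the support of $\phi$ into a standard torus so large that some Hamiltonian diffeomorphism $\tau$ of the torus displaces the ball. Extend $\phi$ by the identity. The commutator $\psi=\phi\tau\phi^{-1}\tau^{-1}$ is Hamiltonian, because $\Ham$ is a normal subgroup of the symplectomorphism group.

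The maps $\phi$ and $\tau\phi^{-1}\tau^{-1}$ have disjoint supports. So $\psi\ne\id$ and $\psi^k=\phi^k\tau\phi^{-k}\tau^{-1}$. If $\phi^{k_i}\to\id$ uniformly, then $\psi^{k_i}\to\id$ uniformly, which contradicts Theorem \ref{thm:A}.
\end{proof}

\section{Discussions}

\subsection{General aspherical manifolds}

We do not settle Question \ref{question} for non-autonomous maps on manifolds that fail condition (B). The proof shows what a counterexample would require. There would be contractible orbits of period $r=o(p)$ whose action and degree are both negative of order $p$. Any argument excluding such orbits can replace Lemma \ref{lem:location}. For instance, the proof applies on every closed symplectically aspherical manifold to maps generated by Hamiltonians that are constant in space outside a Darboux ball, since their actions grow at most linearly.

\subsection{A single field}

The characteristic in the proof of Theorem \ref{thm:B} grows with the iterate. This is why the theorem concerns $\gm$ and $\gamma_\Z$. It suffices for Hofer's metric and for the $C^0$-metric, which control all characteristics at once. It does not give the $\gamma$-rigidity conjecture over a fixed field.

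\begin{question}
Can a non-trivial Hamiltonian diffeomorphism of $T^{2n}$, $n>1$, be recurrent for $\gamma_\Q$ or for $\gamma_{\F_2}$?
\end{question}

By Theorem \ref{thm:A}, such a map would be a dynamical instance of the gap between field and integer coefficients found in \cite{KS}.

\subsection{Hamiltonian homeomorphisms}

Both sides of the inequality in Theorem \ref{thm:C} are $C^0$-continuous by \cite{BHS21}. So it holds for Hamiltonian homeomorphisms as well. The proof of Theorem \ref{thm:B} uses smoothness through Lemma \ref{lem:location}, and we do not know whether its conclusion extends to them.

\end{document}
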